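# Sorting with Few Comparisons per Element, without Expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fragile complexity of a comparison algorithm is the largest number of comparisons in which one element takes part. The known deterministic sorting algorithms of fragile complexity $O(\log n)$ come from the AKS network. Afshani et al. asked whether its expander graphs can be avoided. We show that they can: a short variant of mergesort has fragile complexity about $55\log_2 n$, where the previous constant was 1830. A second elementary algorithm sorts in $O(\log n)$ rounds of disjoint comparisons. For randomized sorting we determine the fragile complexity to first order: it is $(2+o(1))\log_2 n$. Finally, we answer another question of Afshani et al. The optimal expected number of comparisons that the median undergoes in median finding is $(1+o(1))\log_2\log_2 n$.

## 1. Introduction

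Keys are distinct, logarithms are binary, and randomized algorithms must always answer correctly. The *load* of an element is the number of comparisons in which it takes part. The maximum load is the *fragile complexity* of Afshani et al. [1]. A *round* is a set of comparisons between disjoint pairs, which may be chosen using the outcomes of earlier rounds. An algorithm with $T$ rounds has maximum load at most $T$, and a sorting network of depth $T$ is such an algorithm.

### Previous results

Batcher's network [3] has depth $O(\log^2 n)$. Ajtai, Komlós and Szemerédi [2] obtained depth $O(\log n)$ using expanders. The constant was brought to 6100 by Paterson [12] and to 1830 by Chvátal [5]. To my knowledge, $1830\log n$ is also the best previous deterministic bound for adaptive rounds and for maximum load. Without expanders, Plaxton [13] obtained depth $2^{O(\sqrt{\log\log n})}\log n$. Cole's parallel mergesort [6] copies elements and, as noted in [1], is not known to have small load.

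With randomization, the network of Leighton and Plaxton [9] sorts a shuffled input with high probability in depth about $7.44\log n$. Counting gives the lower bound $2\log n-O(1)$.

For selection, [1] finds the median with expected load $O(\log\log n)$ on the median itself. Bose et al. [4] obtain $O(\log\log r)$ for the element of rank $r$.

Apart from geometric extensions, [1] closes with two questions. Can one sort, or find the median, by simple deterministic algorithms that avoid expanders? Can the median be found with $O(1)$ expected load on the median? We answer both.

### New results

**Theorem 1.** There is a deterministic sorting algorithm, using no expanders, in which every element has load at most $55\log n+O((\log\log n)^2)$.

**Theorem 2.** There is a deterministic algorithm, using no expanders, that sorts in at most $600\log n$ rounds for all large $n$.

**Theorem 3.** There is a randomized sorting algorithm whose maximum load, on every input, is at most $2\log n+O(\log\log n)$ with probability $1-n^{-\omega(1)}$. Every sorting algorithm has an input on which its maximum load exceeds $2\log n-5$ with probability at least $1-2^{-n}$.

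**Theorem 4.** Let $k=\min(r-1,n-r)\ge2$. Every randomized algorithm that selects the element of rank $r$ has an input on which that element has expected load at least $\log\log k-11$. The median can be found with expected load $\log\log n+O(\log\log\log n)$ on the median and $O(n)$ expected comparisons in total.

Theorem 4 also shows that the bound of [4] is optimal for $r\le n/2$.

All the algorithms run in polynomial time. The only outside ingredients in Theorems 1 and 2 are Batcher's networks and Dilworth's theorem. No halver or other pseudorandom object is used. The algorithms are adaptive, so finding a simple sorting *network* of logarithmic depth remains open. So does the best constant in Theorem 1.

Every binary mergesort has maximum load $\Omega(\log^2n)$ [1], because one element can be made expensive in every merge. Our deterministic algorithms avoid this by leaving merges unfinished. They only drive down the number of chains needed to cover the input, and they pay for binary searches once, at the end. Carry-save addition postpones carries in the same way.

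## 2. Finishing an almost completed sort

Write $x\prec y$ if $x<y$ follows by transitivity from the comparisons made so far. The terms *comparable*, *chain*, *antichain*, *down-set* and *linear extension* refer to this known order. The *width* is the largest size of an antichain. By Dilworth's theorem, it is also the least number of chains in a partition into chains.

Batcher's networks [3] sort $2^L$ elements in $L(L+1)/2$ rounds. They merge two chains of total length $n$ in $\log n+O(1)$ rounds.

Fix a threshold, and replace each key in a list by 0 or 1 according to its side of the threshold. Call the list *$d$-nearly sorted* if, for every threshold, the result consists of zeros, then at most $d$ arbitrary bits, then ones.

**Lemma 5** (standard).

(a) A $d$-nearly sorted list can be sorted in two passes, each sorting disjoint blocks of at most $2d$ elements.

(b) If each element is incomparable with at most $d$ others, then every linear extension is $2d$-nearly sorted.

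*Proof.* (a) Sort consecutive blocks of length $2d$, and repeat with the boundaries shifted by $d$. Fix a threshold. If the arbitrary zone lies in one block, the first pass cleans it. Otherwise it crosses a boundary. It does not grow in the first pass, and it lies in the second-pass block centered at that boundary.

(b) Suppose $a$ elements are known to be below $x$. The rank of $x$ and its position in the extension both lie in $[a+1,a+1+d]$. Thus every element is within $d$ of its correct position. ∎

Let $Z$ be a chain $z_1\prec\dots\prec z_m$, and put $z_0=-\infty$ and $z_{m+1}=+\infty$. An element $x\notin Z$ is a *candidate for gap $i$* if neither $x\prec z_i$ nor $z_{i+1}\prec x$. These indices $i$ form a nonempty interval $J_x$. Call $Z$ an *$s$-skeleton* if every gap has at most $s$ candidates. This is essentially the invariant of a quantile summary [8].

**Lemma 6.** Given an $s$-skeleton $Z$, we can make every element incomparable with at most $s^2$ others, using $\lceil\log(n+1)\rceil$ rounds. Each $x\notin Z$ is compared at most $\lceil\log|J_x|\rceil$ times, and each element of $Z$ at most once.

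*Proof.* Color the intervals $J_x$ greedily from left to right with the residues modulo $s$, so that intersecting intervals get different colors. An element $x$ of color $c$ does a binary search among those $z_i$ that are incomparable with it and have $i\equiv c\pmod s$.

If $z_i$ is incomparable with both $x$ and $y$, then $i\in J_x\cap J_y$. Hence no two searches share an element of $Z$, and all searches can run in parallel.

Afterwards $x$ is incomparable with at most $s-1$ elements of $Z$, so it is a candidate for at most $s$ gaps. Two elements outside $Z$ that share no gap are comparable. Thus $x$ is incomparable with at most $(s-1)+s(s-1)$ elements. An element of $Z$ is incomparable with at most $s$. ∎

**Lemma 7.** Any $k$ disjoint chains of total length $n$ can be merged in $2\log n+O(\log^2(2k))$ rounds.

*Proof.* Let the chains be $C_1,\dots,C_k$. Let $C_{ij}$ consist of the elements of $C_i$ whose positions are congruent to $j$ modulo $k$. For all $i<j$ in parallel, merge $C_{ij}$ with $C_{ji}$. This takes $\log n+O(1)$ rounds. Fix a linear extension of the resulting order. It has the following property.

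(∗) Suppose $x$ is followed in its chain by $k$ consecutive elements, and $y$ is preceded in its chain by $k$ consecutive elements. If the former all precede the latter in the extension, then $x\prec y$.

This is clear if $x$ and $y$ lie in the same chain. If $x\in C_i$ and $y\in C_j$ with $i\ne j$, the first group meets $C_{ij}$ and the second meets $C_{ji}$. Those two elements are comparable, and the extension gives the direction.

Cut the extension into windows of $3k^2$ elements, the last possibly shorter. In each full window, some chain has at least $2k+1$ elements, necessarily consecutive in that chain. Select one that has $k$ of them on each side. By (∗), the selected elements form a chain $Z$.

Also by (∗), a selected element is known to exceed everything before its window, except possibly the last $k$ elements there of each chain. The symmetric statement holds after its window. So $Z$ is an $8k^2$-skeleton. Apply Lemma 6, and then Lemma 5 with Batcher's sort on the blocks. ∎

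## 3. Carry-save mergesort: proof of Theorem 1

**Capped merge.** The input is two chains. The output is two lists, *main* and *carry*. While both inputs are nonempty, repeat these steps.

1. Compare the two heads and move the smaller to the end of main.
2. If the other head has now been the larger element four times in this merge, move it to the end of carry.

When one input is empty, append the rest of the other to main.

**Lemma 8.** A capped merge compares each element at most four times. Both outputs are chains, and carry receives at most one fifth of the elements.

*Proof.* An element of carry is compared four times. An element of main is the larger at most three times and the smaller at most once. The four opponents of a carry element go to main, and different carry elements have different opponents. This gives the fraction $1/5$.

An element moved to main is known to be below everything still in the inputs, so main is a chain.

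Let $x$ enter carry before $y$. If they come from the same input, then $x\prec y$. Otherwise, note that both heads were removed in the iteration that removed $x$. So $y$ was later found larger than an element following $x$ in its input. Again $x\prec y$. ∎

**The algorithm.** Start with $n$ *active* chains of length one. Put
$$\eta=\frac1{20+\log n},\qquad \Phi=\sum_{C\text{ active}}\sqrt{|C|}.$$
While an active chain exists, do one of the following.

- If the longest active chain $C$ has $\sqrt{|C|}>\eta\Phi$, *retire* it.
- Otherwise perform a *stage*. List the active chains by decreasing length and pair the first with the second, the third with the fourth, and so on. Add an empty chain if their number is odd. Replace each pair by the nonempty outputs of its capped merge.

Finally, merge the retired chains by Lemma 7.

**Analysis.** Consider a pair with lengths $a\ge b$. By Lemma 8 and concavity, its outputs contribute at most
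$$\left(\sqrt{4/5}+\sqrt{1/5}\right)\sqrt{a+b}\le2\sqrt{0.9}\,\sqrt a$$
to the potential. Let the lengths before a stage be $a_1\ge a_2\ge\cdots$. Then
$$2\sum_{i\text{ odd}}\sqrt{a_i}\le\Phi+\sqrt{a_1}\le(1+\eta)\Phi .$$
So a stage multiplies $\Phi$ by at most $\sqrt{0.9}\,(1+\eta)<1$. A retirement multiplies it by at most $1-\eta$.

Initially $\Phi=n$, and $\Phi\ge1$ while any chain is active. Since $-\log\sqrt{0.9}>0.076$, the number of stages is at most
$$1+\frac{\log n}{0.076-\eta\log e}\le13.2\log n+O(1).$$
The number of retired chains is at most $1+(\ln n)/\eta=O(\log^2n)$.

The stages therefore add at most $52.8\log n+O(1)$ to each load. The final merge adds $2\log n+O((\log\log n)^2)$. ∎

We can now remove the expanders from the linear-work selection algorithm of [1] as well.

**Corollary 9.** The median can be found deterministically, without expanders, with $O(n)$ comparisons and maximum load $O(\log n)$.

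*Proof.* We use the pruning scheme of [1] with a halving sampler in the style of [10]. Let $n$ be large. Maintain a working set $A$, initially the input, and a reserve $R$, initially empty. Repeat the following while $m=|A|\ge100n/\log n$.

First draw a sample, starting from $A$. For $i=1,\dots,\lceil\log\log n\rceil$, split the current set into groups of $1000i^2$, omitting an incomplete group. Sort each group and keep every second element. Step $i$ changes the fraction of elements below any threshold by at most $1/(1000i^2)+O(n^{-1/2})$, so the total change is below $0.01$. The sample has between $m/(3\log n)$ and $m/\log n$ elements. Drawing it costs $O(m)$ comparisons and load $(\log\log n)^{O(1)}$.

Sort the sample by Theorem 1. Compare each other element of $A$ with one sample element from the quantiles $[0.2,0.3]$ and one from $[0.7,0.8]$, spreading these comparisons evenly. This identifies at least $0.18m$ non-sample elements among the lowest $0.31m$ of $A$, and likewise among the highest $0.31m$. Discard $\lceil m/10\rceil$ from each side, and move the sample to $R$.

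Each iteration multiplies $m$ by at most $0.8$, so $|R|\le5n/\log n\le m/20$. Hence the discarded sets lie on opposite sides of the median of $A\cup R$, which is preserved. At the end, sort the $O(n/\log n)$ elements of $A\cup R$.

The work is a geometric sum. There are $O(\log\log n)$ iterations, and each element belongs to at most one completed sample. So the load is $O(\log n)$. ∎

## 4. Logarithmically many rounds: proof of Theorem 2

Capped merging is sequential, so we need another way to reduce the width. We use two recursive phases on sets of size roughly $\sqrt n$, separated by a step of $o(\log n)$ rounds. Sharesort [7] has a recursion of similar shape, but with logarithmic overhead. Our middle step is faster because a block of consecutive elements of a chain can act as one element that makes many comparisons at once.

### 4.1 A network with large gates

The following is essentially the multiway odd–even network of Parker and Parberry [11].

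**Lemma 10.** For integers $s\ge2$ and $t\ge1$, there is a sorting network on $2s^{t+1}$ wires with $t^2$ layers. Each layer consists of disjoint gates, and each gate sorts at most $2s^2$ wires.

*Proof.* We claim that $s$ sorted lists of length $2s^i$ can be merged in $2i-1$ layers. For $i=1$, one gate suffices, even for unsorted lists.

For $i>1$, deal each list cyclically into $s$ sublists. For each $j$, recursively merge the $j$th sublists. Then interleave the $s$ results. At any threshold, the numbers of zeros in the results differ by at most $s$. So the interleaved list is $s^2$-nearly sorted, and two more layers sort it by Lemma 5(a).

An $s$-way mergesort now uses $\sum_{i=1}^t(2i-1)=t^2$ layers. ∎

### 4.2 Aligning chains

Call a partial order *$\kappa$-aligned* if any two disjoint sets of size $\kappa$ contain a comparable pair with one element from each. Induced suborders inherit this property.

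**Lemma 11.** Let the known order on $X$ have width at most $W$. Suppose there is a sorting network on at least $|X|$ wires with $D\ge1$ layers of gates of size at most $q$. Then in $D$ rounds we can make the known order $\kappa$-aligned for every $\kappa>12DqW$.

*Proof.* Partition $X$ into at most $W$ chains. Cut each chain into consecutive *blocks* of $q$ elements, setting aside the remainder. Fewer than $qW$ elements are set aside. Put one block on each wire, and fill the unused wires with dummy blocks larger than all of $X$.

Simulate a gate by a round-robin tournament among its blocks. In the match between blocks $i$ and $j$ of the gate, compare the $j$th element of block $i$ with the $i$th element of block $j$. The block with the larger element wins. Output the blocks in nondecreasing order of their numbers of wins. Each layer takes one round.

Let $Y$ be any down-set of the final known order. Call a block *low* if it is contained in $Y$, *high* if it is disjoint from $Y$, and *mixed* otherwise. There are at most $W$ mixed blocks, since $Y$ meets each chain in a prefix. Since $Y$ is a down-set, high blocks won all their matches against low blocks. Label low blocks 0 and all other blocks 1.

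*One gate.* Consider a gate with $z$ low and $\mu$ mixed blocks. Every high block has at least $z$ wins. A low block with at least $z$ wins loses to at most $\mu-1$ low blocks. If there are $u\ge1$ such blocks, counting the matches among them gives $\binom u2\le u(\mu-1)$, so $u<2\mu$.

Thus at least $z-2\mu$ low blocks precede every high block in the output. If a high block is among the first $z$ outputs, at most $2\mu$ of those outputs have label 1. If none is, at most $\mu$ have label 1. So the output labels differ from the sorted labels in at most $4\mu$ positions.

*The whole network.* A simulated layer therefore differs from an exact layer in at most $4W$ positions. Exact sorting gates never increase the Hamming distance between two 0–1 strings. By induction, the final labels differ from the sorted string in at most $4DW$ positions.

Now account for the mixed blocks and the elements set aside. It follows that some prefix of the final block sequence has a set $\Pi(Y)$ of real elements with
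$$|Y\,\triangle\,\Pi(Y)|\le4DqW+qW+qW\le6DqW .$$

*Alignment.* Let $U,V$ be disjoint sets with no comparable pair between them, and let $Y_U,Y_V$ be the down-sets they generate. Prefixes are nested, so we may assume $\Pi(Y_U)\subseteq\Pi(Y_V)$. Then
$$U\subseteq Y_U\setminus Y_V\subseteq\bigl(Y_U\setminus\Pi(Y_U)\bigr)\cup\bigl(\Pi(Y_V)\setminus Y_V\bigr).$$
Hence $|U|\le12DqW$. ∎

### 4.3 Aligned orders have small separators

**Lemma 12.** Let $X$ be $\kappa$-aligned, where $\kappa=2^h$ and $h\ge1$. There is a partition $X=A\cup S\cup B$ with $|A|,|B|\le|X|/2$ and $|S|\le8\kappa h$, such that $a\prec b$ for all $a\in A$ and $b\in B$.

*Proof.* If $|X|\le6\kappa h$, take $S=X$. Otherwise cut a linear extension into consecutive parts
$$A_0,\ K_1,\dots,K_h,\ K'_h,\dots,K'_1,\ B_0,$$
where each $K_i$ and $K_i'$ has size $3\kappa$, and $|A_0|,|B_0|\le|X|/2$.

Say that a set *reaches* $y$ if one of its elements is $\prec y$. By alignment, any $\kappa$ elements preceding $K_i$ reach at least $2\kappa$ elements of $K_i$.

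Take any $U_0\subseteq A_0$ of size $\kappa$. It reaches $2\kappa$ elements of $K_1$, so some half $U_1$ of it reaches $\kappa$ of them. Those in turn reach $2\kappa$ elements of $K_2$, so some half $U_2$ of $U_1$ reaches $\kappa$ elements of $K_2$. After $h$ steps we find a single element of $U_0$ that reaches $\kappa$ elements of $K_h$.

Let $A$ consist of the elements of $A_0$ that are below at least $\kappa$ elements of $K_h$. We have shown that $|A_0\setminus A|<\kappa$. Define $B\subseteq B_0$ symmetrically using $K'_h$, and let $S$ be the rest. Then $|S|\le6\kappa h+2\kappa$.

Let $a\in A$ and $b\in B$. By alignment, some element of $K_h$ above $a$ is comparable with some element of $K'_h$ below $b$. The extension gives the direction, so $a\prec b$. ∎

Suppose $|X|\le2^L$, and apply Lemma 12 recursively to $A$ and $B$. This uses no comparisons. It partitions $X$ into *bags* of size at most $8\kappa L$, indexed by a binary tree with at most $L+1$ levels. (If $h>L$, the size bound is trivial.) Elements of two bags are comparable unless one bag is an ancestor of the other. Therefore **every antichain meets at most $L+1$ bags**.

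### 4.4 The recursion

For integers $L\ge256$ we define a procedure $\mathrm{Thin}(L)$. It takes at most $2^L$ elements, runs for at most $T(L)$ rounds, and leaves width at most $2^{w(L)}$.

For $L\le512$, use Batcher's sort, so $w(L)=0$ and $T(L)=L(L+1)/2$. For $L>512$, put
$$\lambda=L^{2/3},\qquad L'=\lfloor(L+\lambda)/2\rfloor,\qquad t=\lfloor8L^{1/3}\rfloor,\qquad s=2^{\lceil L/(t+1)\rceil}.$$
Then $L/2\le L'\le9L/16$ and $\log(L+1)\le0.15\lambda$. The network of Lemma 10 has at least $2^L$ wires and $D\le64\lambda$ layers. Its gate size $q$ satisfies $\log q\le0.25\lambda+3$. The procedure has three steps.

1. Split the input into $2^{L-L'}$ groups of size at most $2^{L'}$, and run $\mathrm{Thin}(L')$ on them in parallel. The width is now at most $W=2^{L-L'+w(L')}$.
2. Apply Lemma 11, with a power of two $\kappa\le24DqW$, and form the bags.
3. Run $\mathrm{Thin}(L')$ on all bags in parallel.

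Provided the bags have size at most $2^{L'}$, we can take
$$w(L)=w(L')+\log(L+1),\qquad T(L)=2T(L')+64\lambda. \tag{1}$$
We prove by induction that the bags are this small, and that
$$w(L)\le\tfrac12L^{2/3}-20,\qquad T(L)\le590L-2620L^{2/3}. \tag{2}$$

For $256\le L\le512$, the first bound holds because $256^{2/3}>40$. The second holds because the convex function $(L+1)/2+2620L^{-1/3}$ is below 590 at both endpoints.

For $L>512$, induction gives $w(L')\le\frac12(9/16)^{2/3}\lambda-20\le0.35\lambda-20$. A bag has at most $192\,DqWL\le2^{14}L^{5/3}qW$ elements. The logarithm of this bound is at most
$$14+0.25\lambda+(0.25\lambda+3)+(L-L'+0.35\lambda-20)\le L+\lambda-2-L'\le L',$$
as required. By (1), $w(L)\le0.35\lambda-20+0.15\lambda$, and
$$T(L)\le590(L+\lambda)-2^{1/3}\cdot2620\lambda+64\lambda\le590L-2620\lambda .$$
This proves (2).

The recursion has depth $O(\log L)$, so (1) also gives $w(L)=O(\log^2L)$. To sort, run $\mathrm{Thin}(\lceil\log n\rceil)$, partition into at most $2^{w(L)}$ chains, and apply Lemma 7. The number of rounds is at most $592\log n+O((\log\log n)^4)$. ∎

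## 5. Randomized sorting: proof of Theorem 3

**Lower bound.** A run of maximum load at most $2\log n-5$ makes at most $n\log n-2.5n$ comparisons. For fixed random bits, at most $2^{n\log n-2.5n}\le2^{-n}n!$ input orders have such a run. Averaging over the input orders proves the claim.

For the upper bound, each element will pay about $\log n$ as a searcher and at most about $\log n$ as a pivot. Reusing located elements as pivots, and rotating among nearby pivots, are ideas from [1, 4].

**Generations.** Let $n$ be large, $L=\lceil\log n\rceil$ and $b=L^4$. Shuffle the input. In the analysis we may then take the keys to be independent and uniform in $[0,1]$.

While the number $r$ of remaining elements exceeds $L^6$, remove a group of $\lceil r/L\rceil$ elements. Call the groups $S_1,\dots,S_G$, in reverse order of removal, and call the remainder $S_0$. The sizes $m_g=|S_g|$ satisfy
$$G=O(L^2),\qquad m_1=\Theta(L^5),\qquad m_g\le m_{g+1}\le(1+O(1/L))\,m_g\quad(g\ge1).$$

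With probability $1-e^{-\Omega(L^2)}$, every $g\ge1$ and every interval $I\subseteq[0,1]$ satisfy
$$\bigl|\,|S_g\cap I|-m_g|I|\,\bigr|\le(m_g|I|+b)/L. \tag{3}$$
To see this, apply Chernoff's bound with half the stated deviation to the intervals whose endpoints are multiples of $1/n$. Take a union bound, and round the endpoints of other intervals. From now on, fix keys satisfying (3).

Sort $S_1$ by Theorem 1, at load $O(\log L)$. Then sort the generations in turn, as follows.

**Sorting $S_{g+1}$ using $S_g$.** Cut the sorted set $S_g$ into $M=\lfloor m_g/b\rfloor$ consecutive blocks of size $b$, leaving the largest few elements unused. To *probe* a block is to compare with one of its elements. The elements of a block take turns.

Let $\ell=\lceil\log m_g\rceil$. Each $x\in S_{g+1}$ independently chooses a uniform residue $u$ modulo $2^\ell$, and starts with the index interval $(\alpha,\beta)=(0,M+1)$. For $j=\ell,\ell-1,\dots,0$, it looks for an index $i\equiv u\pmod{2^j}$ with $\alpha<i<\beta$. If there is one, $x$ probes block $i$. It sets $\alpha=i$ if it is the larger element, and $\beta=i$ otherwise.

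By induction, there is at most one such index before step $j$ and none after it. So $x$ makes at most $\ell+1$ comparisons and ends with $\beta=\alpha+1$.

Two searchers whose final values of $\alpha$ differ by at least 2 are comparable. By (3), each searcher is therefore incomparable with $O(b)$ others. Lemma 5, with Theorem 1 for the two passes, sorts $S_{g+1}$ at additional load $O(\log L)$.

**Load on the pivots.** Fix a block $i$. For a searcher $x$, let $j\le\ell$ be maximal with $i\equiv u\pmod{2^j}$. The block can be probed by $x$ only at step $j$. Each value $j<\ell$ has probability $2^{-j-1}$, and $j=\ell$ has probability $2^{-\ell}$.

If $j<\ell$, the indices $i\pm2^j$ are already outside $(\alpha,\beta)$ at that step. So a probe requires $x$ to lie between the minimum of block $i-2^j$ and the maximum of block $i+2^j$. We use 0 or 1 when such a block does not exist. This interval contains at most $(2^{j+1}+2)b$ elements of $S_g$. By (3), it contains at most $(1+O(1/L))(2^{j+1}+2)b$ searchers.

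Thus the number of probes of block $i$ is bounded by a sum of independent indicators, one per searcher, with mean at most
$$2^{-\ell}m_{g+1}+(1+O(1/L))\sum_{j<\ell}2^{-j-1}(2^{j+1}+2)\,b=(\ell+O(1))\,b .$$
The sum exceeds this bound by $b$ with probability $e^{-\Omega(L^3)}$. By a union bound, with probability $1-n^{-\omega(1)}$ every element of every $S_g$ serves as a pivot at most $\log m_g+O(1)$ times.

**Combining the generations.** Let $1\le g<G$, and let $y\in S_g$ lie in block $i$. Suppose block $i+2$ exists. By (3), some $x\in S_{g+1}$ lies between its minimum and maximum. That search ended with $\alpha\ge i+1$, so $y\prec x$. Also $x-y=O(b/m_g)$. If block $i+2$ does not exist, or if $y$ was unused, then $1-y=O(b/m_g)$. The same argument applies below $y$.

Iterate this through the later generations. It follows that $y$ is known to lie between two points of $S_G\cup\{0,1\}$, both within distance $\Delta_g=O(Gb/m_g)$ of $y$.

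By (3), every gap of the chain $S_G$ has length $O(b/m_G)$. Its candidates from $S_g$ lie within $\Delta_g$ of it, so there are $O(Gb)$ of them. Counting all generations and all of $S_0$, we see that $S_G$ is an $O(L^8)$-skeleton. Moreover, for $y\in S_g$,
$$|J_y|=O(m_G\Delta_g+b)=O(L^6n/m_g).$$

Finish with Lemma 6 and then Lemma 5, again using Theorem 1 for the two passes. For $g\ge1$, the total load of an element of $S_g$ is at most
$$\underbrace{\log m_g}_{\text{first search}}+\underbrace{\log m_g}_{\text{pivot}}+\underbrace{\log(n/m_g)}_{\text{last search}}+O(\log L)\le2\log n+O(\log\log n).$$
An element of $S_0$ has load at most $\log n+O(\log L)$.

The algorithm reads the parameters for Lemmas 5 and 6 from the known order. So it is correct even when (3) fails. ∎

## 6. The load of the selected element: proof of Theorem 4

### 6.1 Lower bound

When the median is first touched, many other elements are usually still untouched. This prevents the algorithm from choosing an opponent very close to it.

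**Lemma 13.** Run any deterministic comparison algorithm on $2h+1$ elements in uniformly random order, and let $d,h\ge1$ be integers. The probability that the median is compared, and that its first opponent is within $d$ ranks of it, is at most $8d/\sqrt h$.

*Proof.* List the elements as $x_1,x_2,\dots$ in order of first appearance in a comparison. Break ties by label, and put untouched elements last. The identity of $x_{t+1}$ is determined by the relative order of $x_1,\dots,x_t$. Hence the ranks of $x_1,x_2,\dots$ form a uniformly random permutation.

The first opponent of $x_{t+1}$, if there is one, is some $x_j$ with $j\le t$ or $j=t+2$. The index $j$ is also determined by the relative order of $x_1,\dots,x_t$.

Condition on that relative order and on $x_{t+1}$ being the median. The ranks of $x_1,\dots,x_t$ then form a uniform $t$-subset of the $2h$ other ranks. If $j=t+2$, the opponent has a uniform rank among these $2h$. It is within distance $d$ with probability at most $d/h$.

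Otherwise the opponent is the $a$th smallest of $x_1,\dots,x_t$, for a fixed $a$. Let $K$ count those of $x_1,\dots,x_t$ that are below the median. The opponent can be within distance $d$ only if $a-d\le K\le a+d-1$. We use the standard bounds $\binom ti\le2^t/\sqrt{t+1}$ and $\binom{2h}h\ge4^h/(2\sqrt h)$. For every $i$ they give
$$\Pr[K=i]=\frac{\binom ti\binom{2h-t}{h-i}}{\binom{2h}h}\le\frac{2\sqrt h}{\sqrt{(t+1)(2h+1-t)}} .$$

The value of $t$ for which $x_{t+1}$ is the median is uniform in $\{0,\dots,2h\}$. By convexity,
$$\sum_{t=0}^{2h}\frac1{\sqrt{(t+1)(2h+1-t)}}\le\int_0^{2h+2}\frac{dv}{\sqrt{v(2h+2-v)}}=\pi .$$
So the probability is at most $d/h+4\pi d\sqrt h/(2h+1)\le8d/\sqrt h$. ∎

Now fix the random bits of a selection algorithm, and give it a uniformly random input order. Let $y$ be the element of rank $r$. For $i\ge1$ put
$$h_i=2^{\,2^{i+1}-2i-2},\qquad\text{so that}\qquad h_i/\sqrt{h_{i+1}}=2^{-i}.$$

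If $i\le\log\log k-2$, then $h_{i+1}\le k$. For such $i$, let $X_i$ be the set of elements within $h_{i+1}$ ranks of $y$. Condition on the labels in $X_i$ and on the ranks of all other elements. Every comparison not internal to $X_i$ now has a fixed outcome. So the algorithm acts as a deterministic algorithm on $X_i$, whose order is uniform and whose median is $y$.

The algorithm must compare $y$ with its successor in rank. Otherwise, exchanging the two would change the answer without changing any outcome. Thus $y$ has a first opponent within $X_i$. By Lemma 13, with probability at least $1-8\cdot2^{-i}$, the rank distance of this opponent lies in $(h_i,h_{i+1}]$.

These ranges are disjoint. Hence the expected load of $y$ is at least
$$\sum_{1\le i\le\log\log k-2}(1-8\cdot2^{-i})\ge\log\log k-11 .$$
Averaging over the random bits and choosing a worst input proves the lower bound.

### 6.2 Upper bound

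We use interpolation search (compare [14]) in a sorted sample, deliberately overshooting at each step. Inputs of bounded size are simply sorted.

Let $L=\lceil\log n\rceil$. Sample each element independently with probability $1/L$, and sort the sample by Theorem 1. In expectation this costs $O(n)$ comparisons, of which $O(1)$ involve the median. By Chernoff's bound, the following holds with probability at least $1-n^{-3}$:
$$\text{every interval of }\ell\ge L^2\text{ ranks contains }\ell/L\pm O(\sqrt\ell)\text{ sampled elements.} \tag{4}$$

Start with virtual pivots $y_{-1}=+\infty$ and $y_0=-\infty$, of ranks $n+1$ and $0$. The rank of each pivot $y_i$ will be known exactly. Let $d_i$ be its rank distance from the median.

While $d_i\ge L^6$, let $y_{i+1}$ be the sampled element reached by moving $\lceil d_i/L+L\sqrt{d_i}\,\rceil$ places in the sample from $y_i$ towards the median. By (4), it lies on the other side of the median, and
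$$\tfrac12L^2\sqrt{d_i}\le d_{i+1}\le2L^2\sqrt{d_i}<d_i/2. \tag{5}$$
In particular, $y_{i+1}$ is not the median, and it lies between $y_{i-1}$ and $y_i$. Find its rank by comparing it with every other element between those two pivots. If any of these assertions is seen to fail, sort the whole input. Runs violating (4) contribute $o(1)$ to the expected costs.

Each step compares the median once, and the total work is geometric. By (5),
$$\frac{d_{i+1}}{4L^4}\le\sqrt{\frac{d_i}{4L^4}},$$
so there are at most $\lceil\log\log n\rceil$ steps.

At the end $d_i<L^6$, and (5) gives $d_{i-1}\le4L^8$. The median therefore has a known rank among the $O(L^8)$ elements between the last two pivots. Pad that set with dummy extreme keys to make the target its median, and recurse.

The expected work is $O(n)$. The expected load $F(n)$ of the median satisfies
$$F(n)\le\log\log n+O(1)+\max_{m=O(\log^8n)}F(m).$$
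Hence $F(n)\le\log\log n+O(\log\log\log n)$. ∎
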